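\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\JJ}{\mathcal J}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[The sharp threshold for smooth manifolds]
{The sharp $L^p$ threshold for functions with Fourier support on smooth manifolds of any dimension and codimension}
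\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B10; Secondary 42B20, 03C64}
\keywords{Fourier support, Fourier uniqueness, high codimension, oscillatory integrals, random manifolds}

\begin{document}

\begin{abstract}
Let $1\le m<d$. We determine exactly the exponents $p$ for which some smooth $m$-dimensional submanifold of $\R^d$ supports the Fourier transform of a nonzero $L^p$ function. The answer is $p>p_*(m,d)$, where $p_*(m,d)$ is an explicit rational number. Agranovsky and Narayanan found this threshold for $d\le 2m$, where it equals $2d/m$.

We prove uniqueness on every smooth manifold for $p\le p_*(m,d)$, including the endpoint. We also show that almost every polynomial manifold of large degree attains the threshold. The main ingredient is the sharp decay exponent for every moment of order $p\ge2$ of an oscillatory integral with a random polynomial phase, in any number of variables.
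\end{abstract}
\maketitle

\section{Introduction and main results}

Fix integers $1\le m<d$. How integrable can a nonzero function on $\R^d$ be if its Fourier transform lives on a smooth manifold of dimension $m$? In other words, for which $p$ does the implication
\begin{equation}\label{eq:unique}
 f\in L^p(\R^d),\quad \supp\widehat f\subset\mathcal M\quad\Longrightarrow\quad f=0
\end{equation}
hold for \emph{every} such manifold $\mathcal M$?

Agranovsky and Narayanan \cite{AN} proved \eqref{eq:unique} for $p\le 2d/m$ and showed that this range is optimal when $d\le2m$. In higher codimension the range is larger. For the moment curve and its perturbations, Guo, Iosevich, Zhang, and Zorin-Kranich \cite{GIZZ} obtained $p<1+d(d+1)/2$, which is sharp by \cite{AKC}. Cao, Li, Miao, and Pang \cite[Proposition~7.13]{CLMP} obtained $p<1+P/m$ for smooth graphs, where $P$ is the least total degree of $d$ distinct nonconstant monomials in $m$ variables. For manifolds of finite type with a common rank profile, Cao and Pham \cite{CP} replaced $P$ by a volume exponent $P_{\mathcal M}\ge P$ and $m$ by the Hausdorff dimension of the support, and they proved endpoint results. Deodhar \cite{Deo} used degenerate normal Hessians to improve on $2d/m$ whenever $d>2m$. Bi and Sun \cite{BS} used rotated boxes to obtain a larger range on Parsell--Vinogradov manifolds.

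These theorems give ranges of uniqueness. To show that a range is the best one valid for all manifolds, one has to produce a manifold with no further obstruction. When $m\ge2$ and $d>2m$, we know of no such example in the literature. The difficulty is that some of the phases $x\cdot F(u)$ attached to a parametrization $F$ must have degenerate critical points, and for large $m$ or $d$ these are beyond any classification.

We answer the question for all $m$ and $d$.

\begin{definition}
For $k\ge2$, put $D_k=\binom{m+k}{m}-1$ and $A_k=\binom{m+k}{m+1}$. Define
\begin{equation}\label{eq:pstar}
 p_*(m,d)=\max_{k\ge2,\ 0\le j\le m}
 \left(1+A_k+\frac{k(k+1)(d-D_k)+j(m-j)}{m(k+1)-j}\right).
\end{equation}
\end{definition}

Thus $D_k$ counts the nonconstant monomials of degree at most $k$, and $mA_k$ is their total degree. We write $\e(t)=e^{2\pi it}$.

\begin{theorem}\label{thm:main}
Let $1\le m<d$.
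\begin{enumerate}
\item[(i)] Let $\mathcal M\subset\R^d$ be an $m$-dimensional $C^\infty$ submanifold. Then \eqref{eq:unique} holds for $1\le p\le p_*(m,d)$.
\item[(ii)] Let $\psi\in C_c^\infty(\R^m)$, and let $n\ge3$ satisfy $A_{n-1}+m>p_*(m,d)$. For almost every polynomial map $F:\R^m\to\R^d$ of degree at most $n$, the function
\[
 x\mapsto\int \e(x\cdot F(u))\psi(u)\,du
\]
belongs to $L^p(\R^d)$ for every $p>p_*(m,d)$.
\end{enumerate}
Consequently, \eqref{eq:unique} holds for all smooth $m$-dimensional submanifolds of $\R^d$ if and only if $p\le p_*(m,d)$.
\end{theorem}

Part (i) needs no assumption on curvature, type, or rank. The exponent of \cite{CLMP} is the largest term in \eqref{eq:pstar} with $j=0$, and Deodhar's exponents are the terms with $k=2$. The terms with $k\ge3$ and $0<j<m$ are further obstructions. Part (ii) says that the list is now complete. We do not address manifolds of low regularity or the sharp threshold for fractal subsets.

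\begin{example}
For surfaces in $\R^{14}$, the results of \cite{CLMP} and \cite{Deo} give uniqueness for $p<21$ and $p\le37/2$, respectively. For a surface with the generic rank profile, \cite{CP} gives $p\le21$. The true threshold is $p_*(2,14)=21+\frac19$.
\end{example}

Part (ii) comes from a theorem about random phases. Let $\PP_n$ be the space of real polynomials of degree at most $n$ on $\R^m$, with the Euclidean norm on coefficients. Put
\[
 I(P)=\int \e(P(u))\psi(u)\,du,\qquad
 \mathcal I_p(\lambda)=\int_{\phi\in\PP_n,\ \|\phi\|\le1}|I(\lambda\phi)|^p\,d\phi .
\]
Set $p_{k,j}=A_k+2j-m$ and
\begin{equation}\label{eq:tau}
 \tau(p)=\frac{mp}2-\sum_{k\ge2}\sum_{j=1}^m\frac{(p-p_{k,j})_+}{k(k+1)}.
\end{equation}

\begin{theorem}\label{thm:moments}
Let $m\ge1$, $n\ge3$, and $2\le p\le A_{n-1}+m$. Let $\psi\in C_c^\infty(\R^m)$ have nonzero integral. Then, for every $\eps>0$ and all $\lambda\ge1$,
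\[
 \lambda^{-\tau(p)}\lesssim\mathcal I_p(\lambda)\lesssim_\eps\lambda^{-\tau(p)+\eps}.
\]
The upper bound holds for every $\psi\in C_c^\infty(\R^m)$.
\end{theorem}

The number $p_*(m,d)$ is the solution of $\tau(p)=d$. The double sum in \eqref{eq:tau} measures the effect of caustics. In optics such corrections are called \emph{twinkling exponents}. Berry \cite{Berry} derived them for $m\le2$ by a physical argument based on the classification of catastrophes. Our proof uses no classification.

\subsection*{Proof outline}
\noindent\textit{Lower bounds.} We test against boxes with $j$ sides of length $\lambda^{-1/(k+1)}$ and $m-j$ sides of length $\lambda^{-1/k}$, in all orientations. Averaging over orientations appears in \cite{BGZZ,BS} for Parsell--Vinogradov manifolds. On an arbitrary manifold the dual boxes may overlap heavily, and we control this with a Jacobian weight.

\smallskip\noindent\textit{Upper bounds.} We estimate the measure of the set of phases for which $I(P)$ is large. There are three steps.
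\begin{enumerate}
\item[(i)] We replace $\e(P)$ by a semialgebraic function of $P$, in a variant of the stationary set method of Basu, Guo, Zhang, and Zorin-Kranich \cite{BGZZ}. We then rescale so that the integral does not concentrate near hyperplanes, in the spirit of Bourgain and Guth \cite{BG}.
\item[(ii)] A large family of such phases has a large convex body of tangent vectors $Q$. Differentiating local averages along the family gives a pointwise inequality for $Q$ at every scale. It is a quantitative relative of Teissier's principle \cite{Tei} that the variation of an equisingular family is controlled by the gradient.
\item[(iii)] We bound the volume of this body by restricting to hyperplanes and filtering by cones. The bookkeeping resembles the Horace method \cite{AH}, and the count of derivatives at a single point is close to Gressman's in \cite{Gr}.
\end{enumerate}

\subsection*{Organization}
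Section~\ref{sec:prelim} collects the tools. The lower bounds are proved in Section~\ref{sec:lower} and the upper bounds in Section~\ref{sec:upper}. Sections~\ref{sec:app} and~\ref{sec:ex} contain applications and examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ with $C$ independent of $\lambda$ and of the phase, and $X\approx Y$ if $X\lesssim Y\lesssim X$. The closed unit ball of $\R^m$ is $\B$. For an affine subspace $L$, the polynomials on $L$ of degree at most $k$ form the space $\PP_k(L)$. Convex sets of polynomials are always symmetric about $0$.

If $\Lambda$ is such a set and $\pi$ is a bounded linear surjection with a bounded right inverse, then
\begin{equation}\label{eq:fibre}
 |\Lambda|\lesssim|\pi\Lambda|\,|\Lambda\cap\ker\pi|,
\end{equation}
because the central section is the largest. For functions on a fixed cube we use the Landau--Kolmogorov inequality
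\begin{equation}\label{eq:LK}
 \|g\|_{C^s}\lesssim_N K^s\bigl(\|g\|_\infty+K^{-N}\|g\|_{C^N}\bigr),\qquad s\le N,\quad K\ge1 .
\end{equation}
Every compact $Y\subset\R^m$ has a \emph{norming set}: a subset $Y'$ of at most $\dim\PP_n$ points with $\sup_Y|Q|\le\dim\PP_n\cdot\max_{Y'}|Q|$ for all $Q\in\PP_n$. One obtains it by maximizing an evaluation determinant.

\subsection{The exponents}
For $k\ge2$ and $0\le j\le m$, put
\[
 \ell_{k,j}(p)=D_k+(p-A_k-1)\Bigl(\frac{m-j}k+\frac j{k+1}\Bigr)-\frac{j(m-j)}{k(k+1)}.
\]
Direct computation gives
\[
 \ell_{2,0}(p)=\frac{mp}2,\qquad \ell_{k,j-1}(p)-\ell_{k,j}(p)=\frac{p-p_{k,j}}{k(k+1)},\qquad \ell_{k,m}=\ell_{k+1,0}.
\]
The numbers $p_{k,j}$ with $1\le j\le m$ increase in lexicographic order, and $p_{2,j}=2j+2$. Hence $\tau=\min\ell_{k,j}$, and $\tau=\ell_{k,j}$ from $p_{k,j}$ up to the next breakpoint. It follows that $\tau$ is strictly increasing, that $\tau(p_*)=d$, and that $p_*>2$. At the breakpoints,
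\begin{equation}\label{eq:break}
 \tau(p_{k,j})=D_k+\frac{j(j-1)}{k+1}-\frac{(m-j)(m-j+1)}k .
\end{equation}

\begin{lemma}\label{lem:pairs}
If $c_1\ge\dots\ge c_s$ are real, then $\sum_{a\le b}(2c_a+c_b)_+\ge\sum_{a\le b}2c_a$.
\end{lemma}
\begin{proof}
The difference is $\sum_{a\le b}\max(c_b,-2c_a)$. For $t>0$, let $n_+(t)$ count the indices with $2c_a>t$, and let $n_-(t)$ count those with $-c_a>t$. Sorting the pairs by their signs, we find that the difference equals
\[
 \int_0^\infty\Bigl[\tfrac12\tbinom{n_++1}2+2\tbinom{n_-+1}2-n_+n_-\Bigr]dt
 \ge\int_0^\infty\bigl(\tfrac12n_+-n_-\bigr)^2dt. \qedhere
\]
\end{proof}

\subsection{Definable sets}
The word \emph{definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DMM}. Our definable sets and functions will belong to finitely many definable families, in which $\lambda$, the phase, and the scales are parameters. The constants in the following standard facts are uniform in such families.
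\begin{enumerate}
\item[(D1)] The integral of a bounded semialgebraic function over a bounded semialgebraic set is a definable function of the parameters \cite[Theorem~1.3]{CM}.
\item[(D2)] A definable set is a union of $O(1)$ cells. A definable function is $C^N$ off a set of lower dimension, and in one variable it has $O(1)$ intervals of monotonicity. One can choose a point definably from each member of a definable family of nonempty sets. See \cite{vdD}.
\item[(D3)] The $t$-neighborhood of a definable subset of the unit cube with empty interior has measure $O(t)$ for $t\le1$; see \cite{YC}. In particular, a definable subset of measure $\gtrsim1$ contains a cube of side $\gtrsim1$.
\item[(D4)] If $g=O(1)$ is definable on the unit cube, then $\|g\|_{C^N}\lesssim1$ on some subcube of side $\gtrsim1$.
\end{enumerate}
To get (D4), note that $\int|\nabla g|\lesssim1$ by (D2), apply (D3), and iterate.

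\begin{lemma}\label{lem:tangent}
Let $S\subset\R^a$ be definable with $0<|S|<\infty$, and let $g:S\to\R^b$ be definable with $g=O(1)$. For a set of $P\in S$ of positive measure,
\[
 |\{\dot P\in\R^a:|Dg(P)\dot P|\le1\}|\gtrsim|S|.
\]
\end{lemma}
\begin{proof}
The fibers of a definable map have $O(1)$ isolated points. By the area formula, the absolute value of each $a\times a$ minor of $Dg$ has integral $O(1)$. Thus all these minors are $O(1/|S|)$ on half of $S$. If they all vanish at $P$, the set in question has infinite volume. Otherwise apply Cramer's rule to the largest one.
\end{proof}

\subsection{Curved boxes}
Let $L$ be an affine space of dimension $l$. A \emph{box} in $L$ with \emph{radii} $\delta_1\le\dots\le\delta_l$ is a definable map $\Phi:[-1,1]^l\to L$ whose \emph{frame} $v_i=\delta_i^{-1}\partial_i\Phi$ satisfies
\[
 \|v_i\|_{C^N}\lesssim1,\qquad |v_1\wedge\dots\wedge v_l|\gtrsim1 .
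\]
We use the same word for the image. The \emph{center} is $\Phi(0)$, and the \emph{middle half} is the image of $[-\frac12,\frac12]^l$. The middle half has measure $\gtrsim\delta_1\cdots\delta_l$. Restricting to a subcube of side $\gtrsim1$ and rescaling gives a box with the same radii. We can also decrease any radius by rescaling its variable.

\begin{lemma}\label{lem:box}
Let $B\subset\R^m$ be definable, lie in a ball of radius $O(1)$, and satisfy $|B|\ge\lambda^{-O(1)}$. Then $B$ contains a box with $\delta_1\cdots\delta_m\gtrsim|B|(\log\lambda)^{-m}$.
\end{lemma}
\begin{proof}
For $m=1$ use (D2). For $m\ge2$, let $\Sigma_t=\{u:\dist(u,B^c)=t\}$. By the coarea formula and (D3), some $t>0$ has $t\,\mathcal H^{m-1}(\Sigma_t)\gtrsim|B|/\log\lambda$. By (D2), after a permutation of coordinates, $\Sigma_t$ contains the graph of a definable $C^1$ function $g$ over an open set $B'$, with $|\nabla g|\le\sqrt m$ and $|B'|\gtrsim\mathcal H^{m-1}(\Sigma_t)$. Induction gives a box $\Phi'$ in $B'$. Put
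\[
 \Phi(y',y_m)=\bigl(\Phi'(y'),\,g(\Phi'(y'))+ty_m/2\bigr).
\]
Its frame is bounded and nondegenerate. Apply (D4) to the frame and reorder the radii.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(i)}\label{sec:lower}

Let $\Gamma\in C_c^\infty(\R^m;\R^{d-m})$, and let $\mu$ be a compactly supported distribution on $\R^m$ with $\langle\mu,1\rangle=1$. For $x=(x',x'')\in\R^m\times\R^{d-m}$, put
\begin{equation}\label{eq:layer}
 f(x)=\bigl\langle\mu,\e(x'\cdot u+x''\cdot\Gamma(u))\bigr\rangle .
\end{equation}
Given $p\ge2$, choose $(k,j)$ with $\tau(p)=\ell_{k,j}(p)$. If $k=2$, then $p\ge2j+2$. Set $\rho=\lambda^{-1/(k+1)}$. Fix $\chi_0\in C_c^\infty(\R^m)$ whose integer translates sum to one. For $\theta\in\rho\Z^m$, let $\mu_\theta=\chi_0((\cdot-\theta)/\rho)\mu$, and define $f_\theta$ from $\mu_\theta$ by \eqref{eq:layer}. Only $O(\rho^{-m})$ values of $\theta$ occur.

\begin{proposition}\label{prop:lower}
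We have $\sum_\theta\int_{|x''|\le\lambda}|f_\theta(x)|^p\,dx\gtrsim\lambda^{d-\tau(p)}$.
\end{proposition}

\begin{proof}
The numbers $c_\theta=\langle\mu_\theta,1\rangle$ sum to one, so
\begin{equation}\label{eq:ctheta}
 \sum_\theta|c_\theta|^p\gtrsim\rho^{m(p-1)}.
\end{equation}
Fix $\theta$ and write $u=\theta+\rho v$. For $|x''|\le\lambda$, the phase in \eqref{eq:layer} is $P(v)+R(v)$, where $P$ is its Taylor polynomial of degree $k$. All derivatives of $R$ are $O(1)$ on bounded sets. The coefficients of $P$ of degree $i\ge2$ are linear in $x''$, independent of $x'$, and $O(\lambda\rho^i)$.

\smallskip\noindent\textit{The case $k\ge3$.} Put $\delta=\lambda^{-1/k}/\rho$ and $V=\rho^m\delta^{m-j}$. For bounded $g=(g_0,\dots,g_j)\in(\R^{m-j})^{j+1}$, introduce coordinates $(t,s)\in\R^j\times\R^{m-j}$ by
\[
 v=\Bigl(t,\ g_0+\sum_{a=1}^jt_ag_a+\delta s\Bigr).
\]
Let $P^g(t,s)$ be $P$ in these coordinates. Let $\xi_g$ be its linear part, and let $Y_\nu$, $2\le|\nu|\le k$, be its higher coefficients. Then $|Y_\nu|\lesssim W_\nu$, where $W_\nu=\lambda\rho^{|\nu|}\delta^{i}\ge1$ and $i$ is the degree of the monomial in $s$. Also $\prod W_\nu=\lambda^{D_k-m}V^{A_k-1}$. Set
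\[
 \Omega_g=\{x'':|x''|\le\lambda,\ |Y_\nu|\le1\text{ for all }\nu\}.
\]

Let $y_0\in\R^{m-j}$ list the coefficients of the monomials $s_b$ in $P^g$. For $1\le a\le j$, let $y_a$ list those of $t_a^{k-1}s_b$. For fixed $x$, the vector $y_a$ is a polynomial in $g_a$ alone. Its derivative is $H_a/\delta$, where $H_a$ is symmetric. Up to factors of two, the entries of $H_0$ and $H_a$ are the coefficients of $s_bs_c$ and $t_a^{k-2}s_bs_c$. Since $k\ge3$, these monomials are distinct and have $W_\nu\ge1/\delta$. Define
\[
 J_g(x'')=\prod_{a=0}^j\max_E\ \delta^{m-j-|E|}\,|\det H_a[E]|,
\]
where $H_a[E]$ runs over principal submatrices, including the empty one. Apply the area formula and B\'ezout's theorem to the maps $g_a\mapsto((y_a)_E,(g_a)_{E^c})$. For every $x$ and $T\ge1$, this gives
\begin{equation}\label{eq:overlap}
 \int_{|g|\lesssim1,\ |y|\le T}J_g\,dg\lesssim(T\delta)^{(j+1)(m-j)}.
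\end{equation}

We claim that, for every $g$,
\begin{equation}\label{eq:mass}
 \int_{\Omega_g}J_g\,dx''\gtrsim\lambda^{d-m}\prod W_\nu^{-1}=\lambda^{d-D_k}V^{1-A_k}.
\end{equation}
Write $Y$ as a matrix applied to $z=x''/\lambda$. Choose a minor of largest absolute value among all sizes, the empty minor being one. Let $\mathcal N$ be its set of rows; the minor is $O(\prod_{\mathcal N}W_\nu)$. Take as new coordinates the $Y_\nu$ with $\nu\in\mathcal N$ and the components of $z$ outside the chosen columns. By Cramer's rule, a cube of small constant side in these coordinates lies in $\Omega_g$. Suppose that $n_a$ of the coefficients forming $H_a$ are outside $\mathcal N$. Deleting at most $n_a$ rows and the same columns leaves a symmetric matrix whose entries on and above the diagonal are independent coordinates. Hence the mean of $J_g$ on the cube is $\gtrsim\delta^{\sum n_a}\ge\prod_{\nu\notin\mathcal N}W_\nu^{-1}$. This proves \eqref{eq:mass}.

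Fix $\chi\in C_c^\infty(\R^{m-j})$ with integral one, and put $c_g=\langle\mu_\theta,\chi(s)\rangle$. Then $\int c_g\,dg_0=\delta^{m-j}c_\theta$, so $\int_{|g|\lesssim1}|c_g|^p\,dg\gtrsim\delta^{(m-j)p}|c_\theta|^p$. For $x''\in\Omega_g$, the nonlinear part $\Theta$ of the phase has bounded derivatives in $(t,s)$. Expand $\chi(s)\e(-\Theta)$, cut off in $t$, as a Fourier integral. The map $x'\mapsto\xi_g$ has determinant $V$, so H\"older's inequality gives, for every $M$,
\[
 |c_g|^p\lesssim_M V\int|f_\theta(x)|^p(1+|\xi_g|)^{-M}dx'.
\]
Multiply by $J_g$ and integrate over $x''\in\Omega_g$ and over $g$. On $\Omega_g$ we have $|y|\lesssim1+|\xi_g|$. Thus \eqref{eq:overlap} and \eqref{eq:mass} give
\[
 \delta^{(m-j)p}|c_\theta|^p\lambda^{d-D_k}V^{1-A_k}\lesssim V\delta^{(j+1)(m-j)}\int_{|x''|\le\lambda}|f_\theta|^p .
\]
By \eqref{eq:ctheta}, the sum in the proposition is $\gtrsim\lambda^{d-D_k}V^{p-1-A_k}\delta^{-j(m-j)}=\lambda^{d-\ell_{k,j}(p)}$.

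\smallskip\noindent\textit{The case $k=2$.} This is the obstruction found in \cite{Deo}; we include a proof in the form we need. Let $H$ be the Hessian of $P$, so that $|H|\lesssim1/\rho$. Put $\Delta=\det(1+H^2)^{1/2}$. Let $\zeta$ be $\e(-\frac12Hv\cdot v-R)$ times a bump equal to one near $\supp\chi_0$. Differentiating $\zeta$ along an eigenvector of $H$ with eigenvalue $h$ costs $1+|h|$. Plancherel's theorem and H\"older's inequality give $\|\widehat\zeta\|_{p'}\lesssim\Delta^{1/2-1/p}$. Therefore
\[
 \int|f_\theta|^p\,dx'\gtrsim\rho^{-m}|c_\theta|^p\Delta^{1-p/2}.
\]

Consider the $j$-planes $\{(t,\sum t_ag_a)\}$ with $|g_a|\le1$. The restriction of $H$ to one of them is described by $mj-\binom j2$ linear forms in $x''$. So it has norm $O(1)$ for a proportion $\gtrsim\rho^{mj-\binom j2}$ of the ball $|x''|\le\lambda$. Conversely, suppose that $H$ is bounded on one such plane, and let $H'$ consist of its last $m-j$ columns. Then $\Delta\approx\det(1+H'^TH')^{1/2}\lesssim\rho^{j-m}$, and the admissible $g$ have measure $O(\Delta^{-j})$. Integrating in $g$ and using $p/2-1\ge j$, we find that the mean of $\Delta^{1-p/2}$ over the ball is
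\[
 \gtrsim\rho^{mj-\binom j2+(m-j)(p/2-1-j)}.
\]
With \eqref{eq:ctheta} and $\rho=\lambda^{-1/3}$, this gives the lower bound $\lambda^{d-\ell_{2,j}(p)}$.
\end{proof}

The function $f_\theta$ is a convolution of $f$ in the variable $x'$. Interpolation between $p=2$ and $p=\infty$ gives
\begin{equation}\label{eq:bessel}
 \sum_\theta\|f_\theta(\cdot,x'')\|_p^p\lesssim\|f(\cdot,x'')\|_p^p .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Suppose that $f\ne0$. Multiplying $\widehat f$ by a test function preserves integrability. We may therefore assume that $\widehat f$ has compact support in a graph $\xi''=\Gamma(\xi')$, and then that $p=p_*$. Since $\widehat f$ has finite order, there is a maximal multi-index $\alpha$ with $(\xi''-\Gamma(\xi'))^\alpha\widehat f\ne0$. This distribution is annihilated by every component of $\xi''-\Gamma(\xi')$, so it is the pushforward to the graph of a distribution on $\R^m$. After one more multiplication, we may assume that $f$ has the form \eqref{eq:layer}.

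As $\tau(p)=d$, Proposition~\ref{prop:lower} gives $\sum_\theta\|f_\theta\|_p^p\gtrsim1$ for all large $\lambda$. For a Schwartz function in place of $f$, the same sum is $O(\rho^{m(p-2)})$ by the Hausdorff--Young inequality. By \eqref{eq:bessel} and density, it tends to zero for every $L^p$ function. This is a contradiction.
\end{proof}

The lower bound in Theorem~\ref{thm:moments} also follows. Take $d=D_n$, $\mu=\psi/\int\psi$, and $\Gamma=(u^\nu)_{2\le|\nu|\le n}$ near $\supp\psi$. Apply Proposition~\ref{prop:lower} and \eqref{eq:bessel} with $c\lambda$ in place of $\lambda$, where $c$ is small. The region $|x'|\ge\lambda/2$ is negligible by nonstationary phase.

\section{Proofs of Theorems~\ref{thm:moments} and~\ref{thm:main}(ii)}\label{sec:upper}

Fix $n\ge3$ and a small $\eps>0$, and let $\lambda$ be large. Put
\[
 K=\lambda^\eps,\qquad \eta=\lambda^{-m-1},\qquad \RR=\{K^{-s}:s\in\Z,\ 1\le s\le3m/\eps\}.
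\]
Fix an integer $N>n$ with $N\eps\ge m+3$. Implicit constants may depend on $m,n,\eps$. We write $X\lessapprox Y$ if $X\lesssim K^CY$, where $C$ depends \emph{only on $m$ and $n$}.

We may take $\psi=\psi_0:=(1-|u|^2)_+^{N+1}$. Indeed, after a dilation any test function is $\psi_0g$ with $g\in C_c^\infty$. Expanding $g$ as a Fourier integral only adds linear terms to the phase, and Minkowski's inequality transfers the bound.

\subsection{Reduction to broad phases}
For $0\le t\le N$, let $h_t$ be the derivative of order $N-t$ of the function $s\mapsto(1-16s^2)_+^{N+2}$. Write $h=h_0$. Then $h_{t+1}'=h_t$ and $\widehat h(1)\ne0$.

\begin{definition}
A polynomial $P$ is \emph{$\delta$-broad} if, for any $s_0$ hyperplanes, there is a function $\zeta$ with $\|\zeta\|_{C^N}\le C_0$, supported in $C_0\B$ at distance at least $1/C_0$ from these hyperplanes, such that $|\int h(P)\zeta|\ge\delta$.
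\end{definition}

The constant $s_0$ is chosen in Lemma~\ref{lem:many} in terms of $m,n,\eps$. The constant $C_0$ is then supplied by the next lemma.

\begin{lemma}\label{lem:ellipsoid}
There is a family $\mathcal T$ of affine maps with the following properties.
\begin{enumerate}
\item[(i)] Each $T\in\mathcal T$ is $T_0\circ\diag(\rho_1,\dots,\rho_m)$, where $T_0$ and $T_0^{-1}$ are bounded affine maps and $1\ge\rho_1\ge\dots\ge\rho_m\gtrsim\lambda^{-2m}$ are dyadic. Each sequence $(\rho_a)$ occurs $O(\prod_a\rho_a^{m-2a})$ times.
\item[(ii)] If $P\in\PP_n$ and $|I(P)|\ge\lambda^{-m}$, then there are $T\in\mathcal T$, $\beta\in\R$, and a dyadic $\delta$ with $\lambda^{-m}\lesssim\delta\lesssim1$ such that $P\circ T-\beta$ is $\delta$-broad and $|I(P)|\lessapprox|\det T|\,\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(\beta)=\int h(P-\beta)\psi$. Then $\int G(\beta)\e(\beta)\,d\beta=\widehat h(1)I(P)$. The function $G$ has compact support and, by (D1) and (D2), $O(1)$ intervals of monotonicity. Hence $|I(P)|\lesssim|G(\beta)|$ for some $\beta$, which we fix.

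For invertible affine $T$ with $T(2\B)\subset2\B$, let $M(T)$ be the supremum of $|\int h(P\circ T-\beta)\zeta|$ over $\zeta$ supported in $\B$ with $\|\zeta\|_{C^N}\le1$. Choose $T$ for which $|\det T|^{1-\eps}M(T)$ is at least half of its supremum. Then $|I(P)|\lesssim|\det T|^{1-\eps}M(T)$. Since $M(T)\lesssim1$, we get $|\det T|\gtrsim\lambda^{-2m}$, $M(T)\gtrsim\lambda^{-m}$, and $|I(P)|\lessapprox|\det T|M(T)$.

Take $\zeta$ whose integral has modulus at least $\frac34M(T)$. Cut out smoothly its part within distance $r$ of a hyperplane. That part is a sum of $O(1)$ bumps adapted to ellipsoids $T'\B$ with $T'(2\B)\subset2\B$ and $|\det T'|\approx r$. By the choice of $T$, it contributes $O(r^\eps\|\zeta\|_{C^N}M(T))$. Remove the $s_0$ hyperplanes one at a time, each time choosing the constant $r$ so that the loss is at most $M(T)/(4s_0)$. This proves broadness with $\delta\approx M(T)$.

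These conclusions survive, with other constants, if we compose $T$ on the right with a bounded affine map having bounded inverse. By the singular value decomposition and Gaussian elimination with pivoting, we may thus take the linear part of $T$ to be $\Pi U\diag(\rho_a)$. Here $\Pi$ is a permutation, and $U$ is bounded, unipotent, and lower triangular, with $(b,a)$ entry a multiple of $\rho_b/\rho_a$. There are $O(\prod_{a<b}\rho_a/\rho_b)$ such matrices. For each of them, $O(\prod_a\rho_a^{-1})$ translations suffice.
\end{proof}

The following estimate is the main step. Let $\mathcal E_{k,j}$ be the space of forms of degree $k+1$ in $u_1,\dots,u_j$.

\begin{proposition}\label{prop:key}
Let $(\mathcal V,\gamma)$ be one of the following pairs, where $3\le k<n$ and $1\le j<m$:
\begin{enumerate}
\item[(a)] $\mathcal V=\PP_2+u_1\PP_2$ and $\gamma=2m+2$;
\item[(b)] $\mathcal V=\PP_k$ and $\gamma=A_k-m+2$;
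\item[(c)] $\mathcal V=\PP_k+\mathcal E_{k,j}$ and $\gamma=A_k-m+2+\binom{j+k}j$.
\end{enumerate}
Let $\mathcal U\subset\mathcal V$ be spanned by nonconstant monomials, let $P_0\in\PP_n$, and let $\lambda^{-m}\lesssim\delta\lesssim1$. Consider the $P\in P_0+\mathcal U$ with $\|P\|\lesssim\lambda$ such that $P-\beta$ is $\delta$-broad for some $\beta\in\R$. They form a set of outer measure $\lessapprox\delta^{-\gamma}$ in $P_0+\mathcal U$.
\end{proposition}

\subsection{Active points and a differential inequality}
Let $\varphi$ be $(1-|u|^2)_+^{N+2}$ times a polynomial, chosen so that $\int\varphi=1$ and the moments of orders $1,\dots,N$ vanish. A \emph{sample} is a triple $(u,L,r)$, where $L$ is an affine subspace, $u\in L$ is a bounded point, and $r\in\RR$. The sample is \emph{active} for $P$ if some $x\in\R^m$ satisfies
\begin{equation}\label{eq:active}
 |x-u|\lesssim r,\qquad \Bigl|r^{-\dim L}\int_Lh(P(v))\,\varphi\Bigl(\frac{v-x}r\Bigr)dv\Bigr|\gtrsim\eta .
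\end{equation}
We also say that $u$ is active in $L$ at scale $r$. The constants in \eqref{eq:active} will be weakened at most $m$ times.

\begin{lemma}\label{lem:active}
Let $P\in\PP_n$ be $\delta$-broad, and let $B$ be the set of points of $2C_0\B$ that are active in $\R^m$ at every scale in $\RR$. Given $s_0$ hyperplanes, the part of $B$ at distance at least $1/(2C_0)$ from them has measure $\gtrsim\delta$.
\end{lemma}
\begin{proof}
Take $\zeta$ from the definition of broadness. Put $r_s=K^{-s}$, $\varphi_s=r_s^{-m}\varphi(\cdot/r_s)$, and $g_s(x)=\int h(P(v))\varphi_s(v-x)\,dv$. The vanishing moments give
\[
 \int h(P)\zeta=\int g_1\zeta+O(K^{-N}),\qquad g_s(x)=\int g_{s+1}(v)\varphi_s(v-x)\,dv+O(K^{-N}).
\]
With $E_s=\{|g_s|\ge\eta\}$ and $S=\#\RR$, iteration yields
\[
 \delta\lesssim\eta+\int|\zeta(x_1)|\prod_{s=1}^S\mathbf 1_{E_s}(x_s)|\varphi_s(x_{s+1}-x_s)|\,dx_1\cdots dx_{S+1}.
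\]
On the support of the integrand, $x_{S+1}$ is within $2r_s$ of each $x_s$. So it lies in $B$ and within $2/K$ of $\supp\zeta$. Integrate in $x_1,\dots,x_S$, in this order, and use $\eta=o(\delta)$.
\end{proof}

Let $Z$ be a set of at most three points, called \emph{pins}. Put $\varrho(u)=\min(1,\dist(u,Z))$, with $\varrho=1$ if $Z$ is empty. We call $Q\in\PP_n$ \emph{tame} at $(u,L,r)$ if
\begin{equation}\label{eq:tame}
 |Q(u)|\le K^2\Bigl(1+\frac{\varrho(u)}r+\sum_{s=1}^nr^s\,|D^s(Q|_L)(u)|\Bigr).
\end{equation}
This condition involves only the restriction of $Q$ to $L$.

\begin{lemma}\label{lem:diff}
Fix $V>0$, the pins, and $O(1)$ affine subspaces. Let $S$ consist of the $P\in P_0+\mathcal U$ with $\|P\|\lesssim\lambda$ for which there are $\beta\in\R$ and a nonempty list of $O(1)$ samples on these subspaces such that
\begin{enumerate}
\item[(i)] the samples are active for $P-\beta$;
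\item[(ii)] every ellipsoid in $\mathcal V$ whose elements have norm at most $\lambda^2$ and are tame at all the samples has volume at most $V$.
\end{enumerate}
Then $S$ is definable, jointly in the fixed data, and $|S|\lesssim KV$.
\end{lemma}

\begin{proof}
Definability follows from (D1). Choose $\beta=O(\lambda)$, the samples, and the points $x$ in \eqref{eq:active} as definable functions of $P$. Let $\mathcal F_s$ consist of the functions $v^\alpha\partial^{\alpha'}\varphi(v)$ with $|\alpha|\le ns$ and $|\alpha'|\le s$. For each sample, put
\[
 G_{t,\zeta}=r^{-\dim L}\int_Lh_t(P(v)-\beta)\,\zeta\Bigl(\frac{v-x}r\Bigr)dv,\qquad
 a_s=\max_{t\le s,\ \zeta\in\mathcal F_s}|G_{t,\zeta}|.
\]
Then $\eta\lesssim a_0\le\dots\le a_N\lesssim1$. Since $K^N\ge\lambda^{m+3}$, some $s<N$ has $a_{s+1}\le Ka_s$. Let $(t,\zeta)$ attain $a_s$. Let $z$ be a nearest pin if $\varrho(u)<1$, and let $z=0$ otherwise.

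Pass to a definable subset $S'\subset S$ on which, for each sample, the data $L,r,s,t,\zeta,z$ are constant, and $a_s\approx a$ and $\varrho(u)+r\approx b$ for constants $a,b$. This loses a power of $\log\lambda$, so we can have $|S'|\gtrsim|S|/K$. Apply Lemma~\ref{lem:tangent} to the bounded functions
\[
 P/\lambda,\qquad\beta/\lambda,\qquad(x-z)/b,\qquad G_{t+1,\zeta}/(Ka),
\]
including the last two for every sample. At some $P\in S'$ we obtain a convex set of directions $\dot P\in\mathcal U$, of volume $\gtrsim|S'|$, along which all these functions have derivative at most one.

For such a direction, put $Q=\dot P-\dot\beta$. Then $\|Q\|\lesssim\lambda$ and
\[
 \dot G_{t+1,\zeta}=r^{-\dim L}\int_LQ\,h_t(P-\beta)\,\zeta\Bigl(\frac{v-x}r\Bigr)dv-\frac1r\sum_i\dot x_i\,G_{t+1,\partial_i\zeta}.
\]
The left side is $O(Ka)$, and the last term is $O(Kab/r)$. Let $\Sigma$ denote the sum in \eqref{eq:tame}. On $L$, the difference $Q-Q(u)$ is a polynomial in $(v-x)/r$ with coefficients $O(\Sigma)$. So the integral term is $Q(u)G_{t,\zeta}+O(Ka\Sigma)$. As $|G_{t,\zeta}|\approx a$, we obtain
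\[
 |Q(u)|\lesssim K\bigl(1+\varrho(u)/r+\Sigma\bigr).
\]
The same bound holds after adding to $Q$ any element of the unit ball of $\mathcal V$. The resulting convex subset of $\mathcal V$ consists of tame polynomials and has volume $\gtrsim|S'|$. Apply (ii) to its John ellipsoid.
\end{proof}

\subsection{Boxes in general position and their slices}
Consider boxes $\Phi^a$ with common radii in an $l$-dimensional space. They are in \emph{general position} if
\begin{equation}\label{eq:gp}
 \bigl|(z_{a_1}-z_a)\wedge\dots\wedge(z_{a_b}-z_a)\wedge v^a_{b+1}\wedge\dots\wedge v^a_l\bigr|\gtrsim1
\end{equation}
for $0\le b\le l$, all distinct indices $a,a_1,\dots,a_b$, and all points of the corresponding boxes. The frame $v^a$ is evaluated at $z_a$.

\begin{lemma}\label{lem:many}
If $P\in\PP_n$ is $\delta$-broad, then the set $B$ of Lemma~\ref{lem:active} contains $nm$ boxes in general position. Their common radii lie in $\RR$ and satisfy $\delta_1\cdots\delta_m\gtrapprox\delta$. Moreover, \eqref{eq:gp} also holds with the standard basis in place of $v^a$.
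\end{lemma}
\begin{proof}
Use Lemmas~\ref{lem:active} and~\ref{lem:box} to choose boxes one at a time, with each center at distance $\gtrsim1$ from the affine span of any $m$ or fewer earlier centers. Round the radii down into $\RR$. There are at most $(3m/\eps)^m$ possible sequences of radii. Thus, for any given $n_1=n_1(m,n)$, a large enough $s_0$ produces $n_1$ boxes with the same radii. A slab of small constant width contains at most $m$ of their centers.

Select $nm$ of these boxes independently at random, and consider \eqref{eq:gp} at the centers. It holds for $b=0$. The determinant with index $b$ is affine in $z_{a_b}$, and its derivative in the direction $v_b^a$ is the determinant with index $b-1$. If the latter is $\gtrsim1$, the former is therefore $\gtrsim1$ except with probability at most $m/n_1$. The same applies to the standard basis. For large $n_1$ some selection satisfies all the inequalities. They extend from the centers to subcubes of small constant side.
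\end{proof}

From now on these radii are fixed, and we put $\delta_{m+1}=1/K$. Sets of hyperplanes are measured with the isometry-invariant measure.

\begin{lemma}[Slicing]\label{lem:slice}
Let $\dim L=l\ge2$. Take $l$ boxes in $L$ in general position, with radii $\delta_1,\dots,\delta_l$. Suppose that their points are active in $L$ at all scales $r\le\delta_l/K$. Then there is a set of hyperplanes $L'\subset L$, of measure $\gtrsim\delta_l^l$, with the following property. The middle half of each box contains a box in $L'$ with radii $\delta_1,\dots,\delta_{l-1}$. The new boxes are in general position in $L'$, and their points are active in $L'$ at all scales $r\le\delta_l/K$.
\end{lemma}
\begin{proof}
Let $\ell_0$ be an affine function with unit gradient that vanishes at the $l$ centers. Let $\sigma$ be an affine function, constant in the direction $\nabla\ell_0$, with coefficients at most $c\delta_l$. Put $\ell=\ell_0-\sigma$ and $L_\sigma=\{\ell=0\}$. By \eqref{eq:gp}, $|d\ell(v_l)|\gtrsim1$ on each box $\Phi$.

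The implicit function theorem, applied to $\ell\circ\Phi/\delta_l$, solves for $y_l$ in terms of $y'=(y_1,\dots,y_{l-1})$ on a small cube. This gives a map $\Psi(y',\sigma)$ into $L_\sigma$ and the middle half of $\Phi$, with frame
\[
 v_i'=v_i-\frac{d\ell(v_i)}{d\ell(v_l)}\,v_l .
\]
So $\Psi(\cdot,\sigma)$ is a box. Wedging with $v_l$ shows that general position is inherited. Also $\Psi$ is $O(1)$-Lipschitz in the constant term $\sigma_0$ of $\sigma$.

Fix $y'$, $r$, and the linear part of $\sigma$. The point $\Psi(y',\sigma)$ is active in $L$. By Fubini's theorem in \eqref{eq:active}, there is a constant $s=O(r)$ such that the integral over $L_{\sigma+s}$ satisfies \eqref{eq:active}. Then $\Psi(y',\sigma+s)$ is active in $L_{\sigma+s}$, provided $\sigma+s$ is in the allowed range. Thus the values of $\sigma_0$ for which activity fails contain no interval of length $Cr$. They form a definable set, so they have measure $O(r)=O(\delta_l/K)$.

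Now integrate in the remaining variables and sum over the boxes and scales. For at least half of the $\sigma$, the bad $y'$ have relative measure $O(1/K)$. By (D3), the good $y'$ contain a cube of side $\gtrsim1$. Restrict $\Psi$ to that cube.
\end{proof}

\subsection{Volume estimates}\label{sec:volume}
Take boxes $\Phi^0,\dots,\Phi^l$ in general position in an $l$-dimensional space $L$, with radii $\delta_1,\dots,\delta_l$ and centers $z_0,\dots,z_l$. Let $x_0,\dots,x_l$ be the barycentric coordinates of this simplex. We view $q\in\PP_\kappa(L)$ as a form of degree $\kappa$ in these coordinates.

Let $\mathcal C_i$ be the space of forms involving only $x_i,\dots,x_l$. For $q\in\mathcal C_i$, the function $\tilde q=q/x_i^\kappa$ is a polynomial in $t=(x_a/x_i)_{a>i}$. Put $f_q=\tilde q\circ\Phi^i$. At a point $z$ of the $i$th box, the kernel of $dt$ is spanned by the vectors $z_a-z$ with $a<i$. Hence \eqref{eq:gp} shows that
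\begin{equation}\label{eq:dt}
 \text{the matrix }\bigl(dt_a(v^i_b)\bigr)_{a,b>i}\text{ has a bounded inverse on }\Phi^i .
\end{equation}
Write $\boldsymbol\delta^\nu=\prod\delta_a^{\nu_a}$ and define
\[
 \JJ(l,\kappa)=\bigl\{(i,\nu):0\le i\le l,\ \supp\nu\subset\{i+1,\dots,l\},\ |\nu|<\kappa\bigr\}.
\]

\begin{lemma}\label{lem:cones}
Let $\Lambda\subset\PP_\kappa(L)$ be convex. Suppose that $|\partial^\nu f_q(0)|\le R_{i,\nu}$ for $(i,\nu)\in\JJ(l,\kappa)$ and $q\in\Lambda\cap\mathcal C_i$. Then
\[
 |\Lambda|\lesssim\prod_{\JJ(l,\kappa)}R_{i,\nu}\,\boldsymbol\delta^{-\nu}.
\]
If $\Lambda$ lies in the subspace of polynomials vanishing on the affine span of $z_0,\dots,z_j$, then its volume in that subspace is bounded by the same product over $\JJ(l,\kappa)\setminus\JJ(j,\kappa)$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:fibre} to $\mathcal C_0\supset\dots\supset\mathcal C_l\supset\mathcal C_{l+1}=0$. The quotient $\mathcal C_i/\mathcal C_{i+1}$ records the terms of $\tilde q$ of degree less than $\kappa$. The map from these terms to the numbers $\boldsymbol\delta^{-\nu}\partial^\nu f_q(0)$ is block triangular with respect to degree. Up to factorials, its diagonal blocks express a form in the basis $dt(v_b^i)$, $b>i$. By \eqref{eq:dt}, its determinant has modulus $\approx1$.

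For the second statement, only the steps $i\le j$ change. There the forms vanish on $U=\{t_a=0\text{ for }a>j\}$, and we keep only the $\nu$ that involve an index greater than $j$. A form killed by these functionals is constant along the span of the $dt(v_b^i)$ with $b>j$. That span is a complement of $U$, uniformly by \eqref{eq:gp}, so the form is zero. The new diagonal blocks are square, and their determinants have modulus $\approx1$ by compactness.
\end{proof}

In the next two lemmas, $\omega$ is a polynomial with $\|\omega\|\lesssim1$ and $|\omega|\gtrsim1$ on the boxes. The polynomials $q$ satisfy $\|q\|\lesssim\lambda^2$ and $\deg(\omega q)\le n$.

\begin{lemma}\label{lem:vertex}
There are $O(1)$ samples $(u,L,r)$, with $u$ in the boxes and $r\le\delta_{l+1}/K$, such that the following holds. Let $(i,\nu)\in\JJ(l,\kappa)$ and $q\in\mathcal C_i$, and suppose that $\omega q$ is tame at the samples. Then
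\[
 |\partial^\nu f_q(0)|\lessapprox1/\delta_{i+1}.
\]
If $z_i$ is a pin, $\nu\ne0$, and $b=\max\supp\nu$, then $|\partial^\nu f_q(0)|\lessapprox\delta_b/\delta_{i+1}$.
\end{lemma}
\begin{proof}
Let $M=1+\sup|f_q|$. Since $\|f_q\|_{C^N}\lesssim\lambda^2\le K^N$, \eqref{eq:LK} gives $\|f_q\|_{C^s}\lesssim K^sM$ for $s\le n$. By \eqref{eq:dt}, a derivative $\partial_{t_a}$ acts on functions of $t$ as $\sum_{b>i}c_{ab}(y)\delta_b^{-1}\partial_{y_b}$, where $\|c_{ab}\|_{C^N}\lesssim1$. Therefore the derivatives of order $s$ of $\omega q=\omega x_i^\kappa\tilde q$ along $L$ are $O((K/\delta_{i+1})^sM)$ on the box.

Take $r=\delta_{i+1}K^{-4}\in\RR$, and let $u$ run over a norming set of the box. The sum in \eqref{eq:tame} is then $O(K^{-3}M)$. Since $|\omega q|\approx|f_q|$, tameness gives
\[
 M\lesssim K^2(1+\max\varrho/r)+M/K .
\]
We absorb the last term and obtain the first bound.

For the second, repeat the argument on the sub-box with the same center and radii $\min(\delta_a,\delta_b)$. There $\varrho\lesssim\delta_b$, the $(i+1)$st radius is still $\delta_{i+1}$, and $\partial^\nu f_q(0)$ is unchanged.
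\end{proof}

\begin{lemma}\label{lem:root}
Let $L=\R^m$. There are $O(1)$ samples on the boxes with the following property. Let $\Lambda$ be an ellipsoid in a space of polynomials, and suppose that $\omega q$ is tame at the samples for all $q\in\Lambda$. Then there is an ellipsoid $\Lambda'$ in the same space with $|\Lambda|\lesssim|\Lambda'|^2$ and
\[
 \|q\circ\Phi^i\|_{C^1}\lessapprox1\qquad(q\in\Lambda',\ 0\le i\le m).
\]
\end{lemma}
\begin{proof}
Use norming sets of the boxes, with all scales in $\RR$. For $q\in\Lambda$, tameness gives $|q|\lesssim K^2(1/r+r\|q\|)$ on the boxes. Optimizing in $r$ gives $|q|\lessapprox(1+\|q\|)^{1/2}$. If $\Lambda$ has semiaxes $s_a$, let $\Lambda'$ have semiaxes $(1+s_a)^{1/2}$ in the same directions. Its elements are $\lessapprox1$ on the boxes. Now apply \eqref{eq:LK}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
There are $O(1)$ possible sequences of radii in Lemma~\ref{lem:many}, so we fix one. Put $w_a=\log(1/\delta_a)$ and $W=w_1+\dots+w_m$. Then $w_1\ge\dots\ge w_m\ge0$ and $e^W\lessapprox1/\delta$. For each $P$ under consideration we will exhibit active samples and bound the volume of an ellipsoid $\Lambda$ as in Lemma~\ref{lem:diff}(ii).

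\smallskip\noindent\textit{Case (a).} Use $m+1$ boxes and no pins. We claim that $Q\in\mathcal V$ is determined by its values and gradients at the centers. If these all vanish, then $Q$ vanishes on each line $z_az_b$, since it has degree at most three. So its cubic part $u_1q(u)$ vanishes at every $z_a-z_b$. The centers have distinct first coordinates, by the last assertion of Lemma~\ref{lem:many}. Thus the quadratic form $q$ vanishes on all edges of a simplex, and $q=0$. Now $Q$ is a quadratic polynomial vanishing on the lines $z_az_b$, and hence $Q=0$.

We have $\dim\mathcal V=(m+1)^2$, so this evaluation map is an isomorphism. Its inverse is bounded by compactness. Lemma~\ref{lem:root} gives $|\Lambda'|\lessapprox e^{(m+1)W}$, and so $|\Lambda|\lessapprox\delta^{-2m-2}$. Lemma~\ref{lem:diff} finishes this case.

\smallskip\noindent\textit{Cases (b) and (c).} Raising $\nu_{i+1}$ by one maps the pairs of $\JJ(l,\kappa)$ with $i<l$ bijectively onto the nonzero multi-indices in $l$ variables of degree at most $\kappa$. Therefore
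\begin{equation}\label{eq:count}
 \sum_{\JJ(l,\kappa)}(w\cdot\nu+w_{i+1})=\binom{l+\kappa}{l+1}(w_1+\dots+w_l)+w_{l+1}.
\end{equation}
If $m=1$, only (b) occurs. Lemmas~\ref{lem:cones} and~\ref{lem:vertex} with $L=\R$ give $|\Lambda|\lessapprox\delta^{-A_k}$, which suffices. Assume from now on that $m\ge2$.

\smallskip\noindent\textit{Step 1: choice of subspaces and pins.} From Lemma~\ref{lem:many}, take $k-2$ disjoint groups of $m$ boxes and one further group of $m+1$ boxes. Apply Lemma~\ref{lem:slice} to each of the first $k-2$ groups. This gives hyperplanes $H_a=\{\ell_a=0\}$, $1\le a\le k-2$, with $|\nabla\ell_a|=1$. By \eqref{eq:gp}, $|\ell_a|\gtrsim1$ on the boxes of all other groups.

Set $L_{m-1}=H_1$ and number its boxes $0,\dots,m-1$. Given $L_l$ with $l\ge2$, slice its boxes $0,\dots,l-1$ to obtain $L_{l-1}$. Choose $z_l$ in the middle half of box $l$ of $L_l$, and $z_0$ in the middle half of box $0$ of $L_1$. After recentering, each $L_l$ carries boxes in general position with centers $z_0,\dots,z_l$. Their points are active in $L_l$ at all scales $r\le\delta_{l+1}/K$. The pins are $z_0,z_1$, and also $z_2$ if $m\ge3$.

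Let $\mathcal D$ denote the list of subspaces and pins. It ranges over a space of bounded measure. For each $P$, the construction succeeds for a set of $\mathcal D$ of measure
\[
 \gtrsim\delta_m^{m(k-3)}\Bigl(\prod_{l=2}^m\delta_l^l\Bigr)\delta_1^2\cdot\delta_1\delta_2=e^{-E_1},
\]
where
\[
 E_1=\sum_{a=1}^maw_a+2w_1+w_2+m(k-3)w_m .
\]
We take the samples of Lemma~\ref{lem:vertex} on all the $L_l$ and $H_a$, and those of Lemma~\ref{lem:root} on the last group. All of them are active.

\smallskip\noindent\textit{Step 2: the volume of $\Lambda$.} In case (b), apply \eqref{eq:fibre} to the chain
\[
 \PP_k\supset\ell_1\PP_{k-1}\supset\dots\supset\ell_1\cdots\ell_{k-2}\PP_2 .
\]
The $a$th quotient is $\PP_{k+1-a}(H_a)$. We estimate it by Lemmas~\ref{lem:cones} and~\ref{lem:vertex} with $\omega=\ell_1\cdots\ell_{a-1}$. Since $\sum_{\kappa=3}^k\binom{m-1+\kappa}m=A_k-m-2$, \eqref{eq:count} shows that these quotients contribute at most
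\[
 (A_k-m-2)(w_1+\dots+w_{m-1})+(k-2)w_m-G+O(\log K)
\]
to $\log|\Lambda|$. Here $G$ is the part of the gain from the pins on $H_1$ given by
\[
 G=\sum_{(i,\nu)\in\JJ(m-1,3),\ i\le2,\ \nu\ne0}w_{\max\supp\nu}.
\]
For the last space in the chain, use Lemma~\ref{lem:root} and then Lemma~\ref{lem:cones} with $l=m$ and $\kappa=2$. It contributes at most $2\sum_{\JJ(m,2)}w\cdot\nu=2\sum_aaw_a$, up to the same error. Thus $|\Lambda|\lessapprox e^{E_2}$, where
\[
 E_2=(A_k-m-2)\sum_{a<m}w_a+(k-2)w_m+2\sum_{a=1}^maw_a-G .
\]

In case (c), we first restrict to $L_j$. The functions $u_1,\dots,u_j$ are uniformly nondegenerate coordinates on $L_j$, by the last assertion of Lemma~\ref{lem:many}. So restriction maps $\mathcal V$ onto $\PP_{k+1}(L_j)$, and its kernel consists of the elements of $\PP_k$ that vanish on $L_j$. We estimate the image by Lemmas~\ref{lem:cones} and~\ref{lem:vertex} on $L_j$. We treat the kernel as before, using the second part of Lemma~\ref{lem:cones} on $H_1$. Every pair $(i,\nu)$ from case (b) occurs once, with the same bound. The additional pairs are those of $\JJ(j,k+1)\setminus\JJ(j,k)$. By \eqref{eq:count}, they add at most $\binom{j+k}jW$ to $E_2$.

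\smallskip\noindent\textit{Step 3: conclusion.} Apply Lemma~\ref{lem:diff} for each fixed $\mathcal D$ and integrate in $\mathcal D$. By Step 1 and Chebyshev's inequality, the set in the proposition has outer measure $\lessapprox e^{E_1+E_2}$, with the extra factor $e^{\binom{j+k}jW}$ in case (c). It remains to show that
\begin{equation}\label{eq:final}
 E_1+E_2-(A_k-m+2)W\le0 .
\end{equation}
The left side is linear in $w$. It is enough to test $w=(1,\dots,1,0,\dots,0)$, with $b$ ones.

If $b=1$, then $G=2$ and the left side equals $-1$. If $2\le b\le m-1$, then
\[
 G=\tbinom{b+2}2+\tbinom{b+1}2+\tbinom b2-3=3\tbinom{b+1}2-2,
\]
and the left side equals $5-4b<0$. For $b=m$, it now suffices to check that the coefficient of $w_m$ is nonpositive. That coefficient is at most $(m+1)k-1-(A_k-m+2)$. For $k=3$ this equals $-(m^2-3m+6)/2<0$. It does not increase with $k$, because $A_{k+1}-A_k=\binom{m+k}m\ge m+1$. This proves \eqref{eq:final} and the proposition.\qed

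\subsection{Summation and proofs of the theorems}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:moments}]
The function $\tau$ is linear between its breakpoints, and $\tau(0)=0$. By H\"older's inequality, it suffices to treat $p=p_{k,j}$ with $2\le k<n$ and $1\le j\le m$.

Let $\pi(T,\delta)$ be the outer measure of the set of $\phi$ in the unit ball such that $\lambda\phi\circ T-\beta$ is $\delta$-broad for some $\beta$. Lemma~\ref{lem:ellipsoid} gives
\begin{equation}\label{eq:sum}
 \mathcal I_p(\lambda)\lessapprox\lambda^{-mp}+\sum_{T,\delta}(\rho_1\cdots\rho_m\,\delta)^p\,\pi(T,\delta).
\end{equation}
After division by $\lambda\rho^\nu$, the coefficients of $\lambda\phi\circ T$ are bounded and have bounded joint density. Fubini's theorem and Proposition~\ref{prop:key} therefore give
\begin{equation}\label{eq:prob}
 \pi(T,\delta)\lessapprox\delta^{-\gamma}\prod_{u^\nu\in\mathcal U}(\lambda\rho^\nu)^{-1}.
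\end{equation}
There is no measurability issue, since the proof of the proposition bounds a definable superset. We claim that, if $k\ge3$ or $(k,j)=(2,m)$, then
\begin{equation}\label{eq:target}
 \pi(T,\delta)\lessapprox\frac{\delta^{-p}\lambda^{-D_k}}{(\rho_1\cdots\rho_m)^{A_k}}
 \prod_{a<j}\bigl(\lambda^{\frac1{k+1}}\rho_a\bigr)^{2(a-j)}\prod_{a>j}\bigl(\lambda^{\frac1k}\rho_a\bigr)^{2(a-j)} .
\end{equation}

\smallskip\noindent\textit{The case $k\ge3$.} Let $\mathcal U$ contain all nonconstant monomials of $\mathcal V$, except those $u_a^{k-1}u_b$ with $j<b\le a$ and $\lambda\rho_a^{k-1}\rho_b<1$. Apply Lemma~\ref{lem:pairs} to the numbers $-\log(\lambda^{1/k}\rho_a)$, $a>j$, in reverse order. Since $k-1\ge2$, the omissions improve \eqref{eq:prob} by the factor
\[
 \prod_{j<b\le a}\min(1,\lambda\rho_a^{k-1}\rho_b)\le\prod_{a>j}(\lambda^{1/k}\rho_a)^{2(a-j)}.
\]
Compared with case (b), case (c) with index $i$ multiplies the bound \eqref{eq:prob} by
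\[
 \Bigl(\delta\prod_{a\le i}\lambda^{\frac1{k+1}}\rho_a\Bigr)^{-\binom{i+k}i}.
\]
Take the geometric mean of these bounds, with weight $2/\binom{i+k}i$ for $1\le i<j$ and the remaining weight on (b). This is possible because $\sum_{i\ge1}2/\binom{i+k}i=2/(k-1)\le1$. The resulting power of $1/\delta$ is $A_k-m+2+2(j-1)=p$, and \eqref{eq:target} follows.

\smallskip\noindent\textit{The case $k=2$, $j=m$.} Here $p=2m+2$, and we use case (a). Let $\mathcal U$ be spanned by the monomials of degrees one and two, and by those $u_1u_au_b$ with $a\le b<m$ and $\lambda\rho_1\rho_a\rho_b\ge1$. Since $\rho_1\ge\rho_a$, Lemma~\ref{lem:pairs} with $c_a=\log(\lambda^{1/3}\rho_a)$ and $s=m-1$ gives \eqref{eq:target}.

In both cases, insert \eqref{eq:target} into \eqref{eq:sum} and use the count in Lemma~\ref{lem:ellipsoid}(i). The power of $\rho_a$ is $(m-2a)+(p-A_k)+2(a-j)=0$. By \eqref{eq:break}, the power of $\lambda$ is $-\tau(p)$. There are $O(\log^{m+1}\lambda)$ choices of the dyadic parameters. Hence $\mathcal I_p(\lambda)\lessapprox\lambda^{-\tau(p)}$.

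\smallskip\noindent\textit{The case $k=2$, $j<m$.} Now $p=2s$ with $s=j+1$, and
\[
 \tau(2s)=ms-(s-1)(s-2)/6 .
\]
We reduce to dimension $j$. Let $X_m$ be the set of $(u,v)\in\B^s\times\B^s$ such that
\[
 \Bigl|\sum_{i=1}^s\bigl(u_i^{\otimes l}-v_i^{\otimes l}\bigr)\Bigr|\le1/\lambda\qquad(l=1,2,3).
\]
Expand $|I|^{2s}$ and integrate against a majorant of the unit ball with small Fourier support. This gives $\mathcal I_{2s}(\lambda)\lesssim|X_m|$. Next work in dimension $j$, with $n=3$ and a nonnegative amplitude that is at least one on the unit ball. Integrating against a compactly supported weight with nonnegative Fourier transform bounds $|X_j|$ by the corresponding moment. By the previous case, $|X_j|\lessapprox\lambda^{-js+(s-1)(s-2)/6}$. So it suffices to prove that
\[
 |X_m|\lesssim\lambda^{-s}|X_{m-1}|\qquad(m\ge s).
\]

Let $\Delta(u)$ be the $(s-1)$-dimensional volume of the simplex with vertices $u_i$. The set $X_m$ is invariant under rotations and under exchanging $u$ and $v$. At the cost of a constant, we may assume that $\Delta(u)\le\Delta(v)$ and that the last coordinate axis makes an angle $\gtrsim1$ with both simplices. Deleting the last coordinate gives $(u',v')\in X_{m-1}$ with $\Delta(u')\lesssim\Delta(v')$. Fix $(u',v')$. The last coordinates of the $u_i$ are the values at $u_i'$ of an affine function with bounded coefficients. They therefore lie in a set of volume $O(\Delta(u'))$. Given $u$, the vector $\sum_iv_{i,m}(1,v_i')$ is prescribed up to $O(1/\lambda)$. This confines the last coordinates of the $v_i$ to a set of volume $O(\lambda^{-s}/\Delta(v'))$. The inequality follows.

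Since $\eps$ is arbitrary, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By scaling, we may choose $F$ uniformly from the unit ball of $(\PP_n)^d$. For $x\ne0$, the polynomial $x\cdot F/|x|$ has a bounded density on the unit ball of $\PP_n$. If $p_*<p\le A_{n-1}+m$, then $\tau(p)>d$, and Theorem~\ref{thm:moments} gives
\[
 \mathbb E\int_{\R^d}|I(x\cdot F)|^p\,dx\lesssim\int_{\R^d}(1+|x|)^{-\tau(p)+\eps}\,dx<\infty
\]
for small $\eps$. Apply this along a sequence $p\downarrow p_*$. The function $I(x\cdot F)$ is bounded, so all larger exponents follow.

Finally, every $F$ close enough to $u\mapsto(u,0)$ embeds a ball containing $\supp\psi$. If $\int\psi\ne0$, we obtain a nonzero function with Fourier support on a smooth manifold. This proves the last assertion of the theorem.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Convolution powers}
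Cao and Pham \cite{CP} deduce from uniqueness that low convolution powers cannot have square integrable densities. Theorem~\ref{thm:main} turns this into an exact criterion.

\begin{corollary}
Let $1\le m<d$, and let $s\ge2$ be an integer. The following are equivalent.
\begin{enumerate}
\item[(i)] Some compactly supported probability measure $\mu$ on a smooth $m$-dimensional submanifold of $\R^d$ satisfies $\mu^{*s}\in L^2(\R^d)$.
\item[(ii)] $d<\tau(2s)$.
\end{enumerate}
For $s\le m+1$, condition (ii) reads $d<ms-(s-1)(s-2)/6$.
\end{corollary}
\begin{proof}
By Plancherel's theorem, $\mu^{*s}\in L^2$ exactly when $\widehat\mu\in L^{2s}$. Such a measure exists if and only if $2s>p_*(m,d)$.
\end{proof}

\subsection{Fourier extension estimates}
\begin{corollary}
Let $\sigma$ be a nonzero, compactly supported, finite positive measure on a smooth $m$-dimensional submanifold of $\R^d$. The estimate $\|\widehat{g\sigma}\|_p\lesssim\|g\|_{L^\infty(\sigma)}$ fails for $p\le p_*(m,d)$. For the measures $\sigma=F_\#(\psi\,du)$ of Theorem~\ref{thm:main}(ii) with $\psi\ge0$, it holds for every even integer $p>p_*(m,d)$.
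\end{corollary}
\begin{proof}
The first statement follows by taking $g=1$. For the second, use $|(g\sigma)^{*s}|\le\|g\|_\infty^s\sigma^{*s}$ and Plancherel's theorem.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The dominant singularities}
The line $\ell_{k,j}$ corresponds to phases with the same weights as
\[
 u_1^{k+1}+\dots+u_j^{k+1}+u_{j+1}^k+\dots+u_m^k .
\]
Theorem~\ref{thm:moments} shows that no other singularity produces a larger power of $\lambda$ in any moment. For $m=2$, the breakpoints are $4,6,10,12,20,22,\dots$. The excess $p-\tau(p)$ takes the values $0,\frac13,1,\frac53,\frac52,\frac72$ at $p=4,6,\dots,14$.

\subsection{Comparison with earlier bounds}
Formula \eqref{eq:break} tells us when the earlier exponents are optimal. The exponent $2d/m$ is sharp exactly for $d\le2m$. For $d>2m$, the best exponent in \cite[Theorem~1.1]{Deo} is sharp exactly when $d\le D_3-m(m-1)/3$. For $d>2m$, the exponent $1+P/m$ of \cite{CLMP} is sharp exactly when
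\[
 D_{k-1}+\frac{m(m-1)}k\le d\le D_k-\frac{m(m-1)}k\qquad\text{for some }k\ge3 .
\]
In particular, for each $m\ge2$ there are infinitely many $d$ for which none of them is sharp. Table~\ref{tab} lists some values.

\begin{table}[htbp]
\centering
\begin{tabular}{@{}lcccc@{}}
\toprule
$(m,d)$ & $2d/m$ & \cite{CLMP} & \cite{Deo} & $p_*(m,d)$\\
\midrule
$(2,5)$ & $5$ & $5$ & $26/5$ & $26/5$\\
$(2,7)$ & $7$ & $8$ & $8$ & $8$\\
$(2,9)$ & $9$ & $11$ & $11$ & $78/7$\\
$(2,14)$ & $14$ & $21$ & $37/2$ & $190/9$\\
$(3,7)$ & $14/3$ & $14/3$ & $19/4$ & $19/4$\\
$(3,19)$ & $38/3$ & $16$ & $16$ & $81/5$\\
$(10,285)$ & $57$ & $79$ & $79$ & $558/7$\\
\bottomrule
\end{tabular}
\caption{Earlier uniqueness exponents and the sharp threshold.}
\label{tab}
\end{table}

\end{document}
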